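\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,url,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\Ex{\mathbb{E}}
\renewcommand\Pr{\mathbb{P}}
\newcommand\cC{\mathcal{C}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\one{\mathbf{1}}
\newcommand\rk{\operatorname{rk}}
\newcommand\Aut{\operatorname{Aut}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Sharp asymptotics for the singularity of random symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly random symmetric $n\times n$ sign matrix is singular with probability $(1+o(1))n^22^{-n}$. This settles a well-known conjecture, and sharpens the estimate $(1/2+o(1))^n$ of OpenAI. The central step is an incidence bound of Szemer\'edi--Trotter type, in which the lines are integral quadratic lattices and the cells are residue classes modulo a prime. Its arithmetic input is a container theorem that holds for all moduli up to $e^{cn}$.
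\end{abstract}

\maketitle

\section{Introduction}

A square matrix is singular as soon as two of its rows, or two of its columns, agree up to sign. For a matrix with independent uniform entries in $\{-1,1\}$, it was conjectured long ago that these events account for almost all of the singularity probability. Koml\'os~\cite{K67} showed that this probability tends to zero, and Kahn, Koml\'os and Szemer\'edi~\cite{KKS} that it is exponentially small. After the work of Tao and Vu~\cite{TV} and Bourgain, Vu and Wood~\cite{BVW}, Tikhomirov~\cite{T} found the exponential rate. Hu, Song and Wu~\cite{HSW} have now proved the conjecture.

Our subject is the uniformly random \emph{symmetric} $n\times n$ matrix $M_n$ with entries in $\{-1,1\}$. Two given rows agree up to sign with probability $2^{1-n}$, so the corresponding conjecture is that $M_n$ is singular with probability $(1+o(1))n^22^{-n}$. It appears in~\cite{CMMM} in the weaker form $\Theta(n^22^{-n})$. Costello, Tao and Vu~\cite{CTV} proved that the probability tends to zero. Their bound was improved by Nguyen~\cite{N}, Vershynin~\cite{V} and Ferber and Jain~\cite{FJ}, and then to $\exp(-c\sqrt n)$ by Campos, Mattos, Morris and Morrison~\cite{CMMM}. Following logarithmic gains in the exponent~\cite{JSS,CJMS1}, Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS2} reached $e^{-cn}$. The strongest previous result, due to OpenAI~\cite{OAI}, is
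$$\Pr\big(\det(M_n)=0\big)=2^{-n+o(n)}.$$
We prove the conjecture in its sharp form, with a power saving.

\begin{thm}\label{thm:main}
For every fixed $\varepsilon>0$,
$$\Pr\big(\det(M_n)=0\big)=\big(n^2+O(n^{7/4+\varepsilon})\big)\,2^{-n}.$$
\end{thm}

The task is to show that an invertible matrix has, on average, $o(n^2)$ non-trivial singular extensions. If it has $m$ of them, then for a prime $p$ somewhat smaller than $m$, the pigeonhole principle gives two extensions that are proportional modulo $p$ in a suitable plane. Exchanging them for two of the old rows gives a matrix whose determinant is divisible by $p^2$. Such a coincidence has frequency $1/p$ among extensions, but only $1/p^2$ among all matrices, and so matrices with many extensions must be rare.

To carry this out we need to understand random symmetric matrices modulo very large integers, and for this we use the following container theorem. Call a symmetric matrix with entries in $\{0,1\}$ \emph{binary}, and let $B_n$ be a uniformly random binary $n\times n$ matrix. Write $\Z_q=\Z/q\Z$. For a vector $\vartheta$ of length $s$ with entries in an abelian group, set
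$$\rho(\vartheta):=\max_a\Pr(x\cdot\vartheta=a)\qquad\text{and}\qquad\mu(\vartheta):=\max_y\Pr(B_s\vartheta=y),$$
where $x$ is uniform in $\{0,1\}^s$. A \emph{container} is a triple $(I,\vartheta,C)$ with $I\subset[n]$, $\vartheta\in\Z_q^I$ and $C\subset\Z_q$. It \emph{contains} $\theta\in\Z_q^n$ if $\theta_I=\vartheta$ and $\theta_j\in C$ for every $j\notin I$.

\begin{thm}\label{thm:containers}
There is $c_0>0$ such that, whenever $1/c_0\le s\le n/2$ and $q\le e^{c_0s}$, there is a family $\cC$ of containers with $|I|=s$ that has the following properties.
\begin{itemize}
\item[$(a)$] Every $\theta\in\Z_q^n$ is contained in a member of $\cC$.
\item[$(b)$] Each member of $\cC$ is either \emph{thin}, meaning that $|C|\rho(\vartheta)\le150/\sqrt s$, or \emph{full}, meaning that $C$ is a subgroup and $|C|\rho(\vartheta)\le1.01$.
\item[$(c)$] $\sum_{(I,\vartheta,C)\in\cC}\mu(\vartheta)\le n^s$.
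\end{itemize}
\end{thm}

Containers were introduced to this problem in~\cite{CMMM}, where they were used for primes up to $\exp(c\sqrt n)$. The larger range here comes from counting the fingerprints $\vartheta$ with the weights $\mu(\vartheta)$, whose sum is controlled by a corank estimate of Liang, Yu and Yu~\cite{LYY}.

Our proof builds on~\cite{OAI}, and is not independent of it. We quote two results of that preprint, and we take from it the idea of studying singular extensions through the pairing on the cokernel. These two results, and the main theorem of the preprint~\cite{LYY}, are stated in Section~\ref{sec:tools} and are used without proof.

Section~\ref{sec:overview} reduces Theorem~\ref{thm:main} to a counting lemma. We prove Theorem~\ref{thm:containers} in Section~\ref{sec:containers} and apply it to cokernels in Section~\ref{sec:apply}. Section~\ref{sec:coarse} gives a rough bound on the number of extensions, and Section~\ref{sec:count} contains the incidence argument. The proof of the initial reduction is in Appendix~\ref{app:red}.

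\section{An overview of the proof}\label{sec:overview}

As in~\cite{OAI}, we pass to binary matrices. Multiply $M_{n+1}$ by a sign, and conjugate it by a diagonal sign matrix, so that its first row consists of ones. The result has the form
\begin{equation}\label{eq:binary}
\widetilde M=\begin{pmatrix}1&\one^T\\ \one&\one\one^T-2B_n\end{pmatrix},
\end{equation}
and $\det\widetilde M=\det(-2B_n)$. Thus $M_{n+1}$ and $B_n$ are singular with the same probability.

Let $A$ be a binary $n\times n$ matrix of corank one, and let $v$ be a primitive integer vector in its kernel. The adjugate of $A$ is $\gamma vv^T$ for a non-zero integer $\gamma$, so deleting the $i$th row and column leaves a matrix of determinant $\gamma v_i^2$. Let $\gamma[b]$ be the largest divisor of $\gamma$ all of whose prime factors divide $b$. We call an index $i$ \emph{good} if
\begin{itemize}
\item[(G1)] $|v_i|\ge\varepsilon_0\|v\|/\sqrt n$, and
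\item[(G2)] $|v_i|=v'v''$ for positive integers $v',v''$ such that $v'\le\exp(n^{0.3})$, $v''$ is odd, and $\gamma[v'']\le\exp(n^{0.99})$.
\end{itemize}
Here $\varepsilon_0>0$ is an absolute constant, chosen in Appendix~\ref{app:red}. Let $\beta_n$ be the probability that $B_n$ has corank one and its last three indices are good.

\begin{lemma}\label{lem:red}
$\Pr\big(\det(B_n)=0\big)=\binom{n+1}{2}2^{-n}+O\big(2^{-n}+\beta_n\big)$.
\end{lemma}

\begin{lemma}\label{lem:count}
$\beta_n\le n^{7/4+o(1)}2^{-n}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemmas~\ref{lem:red} and~\ref{lem:count}]
Apply the two lemmas to $B_{n-1}$, and note that $\binom n22^{1-n}=(n^2-n)2^{-n}$.
\end{proof}

\subsection{An outline of the proof of Lemma~\ref{lem:count}}

We will work at several scales, namely
$$\kappa_j:=n(\log n)^{-j},\qquad\text{and in particular}\qquad\kappa:=\kappa_{20}.$$
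Write $B^{x,a}$ for the symmetric matrix obtained from $B$ by appending the column $x$ and the diagonal entry $a$. For an invertible binary matrix $B$ of size $n-1$, let $\cS(B)$ be the set of $x\in\{0,1\}^{n-1}$ such that, for some $a\in\{0,1\}$, the matrix $B^{x,a}$ is singular and its last index is good. Set $\cS(B)=\emptyset$ if $B$ is singular. Our first step is a rough bound.

\begin{lemma}\label{lem:coarse}
If $n$ is large and $B=B_{n-1}$, then $\Ex\big[\,|\cS(B)|\cdot\one[\,|\cS(B)|>e^\kappa\,]\,\big]\le1$.
\end{lemma}

After this we may ignore any property of $B_{n-1}$ that has probability at most $e^{-\kappa}$.

Now fix the leading $(n-3)\times(n-3)$ block $D$, and regard the $N=2^{n-2}$ ways of appending a row to $D$ as points. A matrix of corank one is the Gram matrix of $n$ vectors in an integral lattice of rank $n-1$. We regard this lattice as a line, so that $\beta_n$ counts collinear triples. Modulo a prime $p$, the points of a line fall into $p+1$ directions, and two points in the same direction give a Gram determinant divisible by $p^2$. Taking $p$ proportional to $k$, each line with $k$ points supplies $\Omega(k)$ such pairs, out of roughly $N^2/k^2$ in total. So there are at most roughly $N^2/k^3$ of these lines. This is the bound of Szemer\'edi and Trotter~\cite{ST}, and the residue classes play the part of the cells in the proof of~\cite{CEGSW}. Each of the $O(\kappa)$ dyadic values of $k$ then contributes about $N^2$ triples.

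Two losses are hidden in this sketch. First, a pair of points may lie on several lines; we bound the moments of this multiplicity in Lemma~\ref{lem:F}. Second, the inner product of two points on a line is an integer, but need not be $0$ or $1$, so we must sum over its possible values. This costs a factor of $n^{3/4+o(1)}$.

\subsection{Notation and quoted results}\label{sec:tools}

Throughout, $n$ is large, $c>0$ is an absolute constant that may change from line to line, $\ell$ is a prime, and $\tau$ is the divisor function. Norms are Euclidean or operator norms. We take $B_t$ to be the leading $t\times t$ block of $B_{t+1}$. Lemmas stated for matrices of size $n$ hold for size $n-O(1)$, with the same $\kappa_j$ and the same proofs.

For a symmetric integer matrix $B$, let
$$G(B):=\big\{\theta\in(\R/\Z)^n:B\theta=0\big\}.$$
If $B$ is invertible, then $G=G(B)=B^{-1}\Z^n/\Z^n$ has order $|\det B|$, which is at most $n^{n/2}$ when $B$ is binary. In that case $\det B$ has at most $n$ distinct prime factors. The group $G$ carries the non-degenerate pairing $\theta^TB\theta'\bmod1$. A subgroup is \emph{isotropic} if the pairing vanishes on it. Isotropic subgroups correspond to lattices $L\supset\Z^n$ on which the form $B$ is integer-valued. We write $d_1,d_2,\ldots$ for the invariant factors of $G$, with $d_{i+1}\mid d_i$. The rank of the Sylow subgroup $G_\ell$ is the corank of $B$ modulo $\ell$. Let $G^\circ$ be the product of the non-cyclic Sylow subgroups, and write $U\le G$ if $U$ embeds in $G$.

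\begin{thm}[Liang, Yu and Yu {\cite[Theorem~1.1]{LYY}}]\label{thm:LYY}
Let $A$ be a real symmetric random $n\times n$ matrix whose entries on and above the diagonal are independent, and have no atom larger than $3/4$. Then $\Pr\big(\rk(A)\le n-k\big)\le2e^{-cnk}$ for all $1\le k\le n$.
\end{thm}

The \emph{height} of a rational subspace $W\subset\R^n$ is the covolume of $W\cap\Z^n$. Set $d(W,W'):=\dim W+\dim W'-2\dim(W\cap W')$.

\begin{thm}[OpenAI~\cite{OAI}]\label{thm:OAI}
The following hold for large $n$.
\begin{itemize}
\item[$(a)$] There is a list of at most $2^{n^2/(\log\log n)^3}$ subspaces of $\R^n$ such that each rational subspace $W$ of height at most $\exp\big(n(\log\log n)^2\big)$ satisfies $d(W,W')\le n/(\log\log n)^3$ for some $W'$ in the list.
\item[$(b)$] With $d_2$ the second invariant factor of $G(B_n)$,
$$\Ex\Big[\one[\det B_n\ne0]\cdot2^{(7/5)\log d_2/\log(n+1)}\Big]\le2^{o(n)}.$$
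\end{itemize}
\end{thm}

Part $(a)$ is a special case of the theorem `Low-height cover' in~\cite[Section~4]{OAI}. Part $(b)$ follows from the proposition `Potential moment' in~\cite[Section~2]{OAI}, in whose exponent each prime power $\ell^e\mid d_2$ has weight at least $(7/5)\log\ell/\log(n+1)$.

\begin{thm}[Regev and Stephens-Davidowitz {\cite[Theorem~1.2]{RS}}]\label{thm:RS}
Let $\Gamma$ be a Euclidean lattice of rank at most $n$, every sublattice $\Gamma'$ of which has covolume at least $\lambda^{\rk\Gamma'}$. Then $\Gamma$ has at most $2\exp\big(O(R^2\lambda^{-2}\log^2n)\big)$ points of norm at most $R$.
\end{thm}

\begin{thm}[\cite{CJMS3} and~\cite{EYY}, respectively]\label{thm:spec}
Fix $\varepsilon>0$.
\begin{itemize}
\item[$(a)$] For all $t>0$, the least singular value of $M_n$ is at most $t/\sqrt n$ with probability $O(t+e^{-cn})$.
\item[$(b)$] With probability $1-n^{-\omega(1)}$, every interval $I\subset\R$ contains at most $\sqrt n\,|I|+n^\varepsilon$ eigenvalues of $M_n$.
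\end{itemize}
\end{thm}

We will also use the following standard fact.

\begin{obs}\label{obs:corank}
With probability at least $1-\exp(-n^{1.1})$, every principal submatrix of $B_n$ has corank at most $n^{0.6}$, over $\Q$ and modulo every prime.
\end{obs}

\begin{proof}
A symmetric matrix of rank $r$ has an invertible principal $r\times r$ submatrix, and the corresponding rows determine all other entries. Corank $j$ therefore has probability at most $2^n2^{-j(j+1)/2}$ over any field. Sum over $j>n^{0.6}$, the submatrices, and the fields $\Q$ and $\F_\ell$ with $\ell\le n^{n/2}$. Larger primes give the same ranks as $\Q$.
\end{proof}

\section{Proof of the container theorem}\label{sec:containers}

Let $\zeta$ be a vector of independent random variables, each equal to $0$ with probability $3/4$, and to each of $\pm1$ with probability $1/8$. Their Fourier transform on $\Z_q$ is
$$g(a):=1-\tfrac12\sin^2(\pi a/q)\ge|\cos(\pi a/q)|.$$
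Fourier inversion gives the usual comparison with a lazy walk (cf.~\cite{KKS}): if $x$ is uniform in $\{0,1\}^k$ and $f\colon\Z^k\to\Z_q^m$ is linear, then for every $y$,
\begin{equation}\label{eq:lazy}
\Pr\big(f(x)=y\big)\le\Pr\big(f(\zeta)=0\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:containers}]
Fix $\theta\in\Z_q^n$. For $I\subset[n]$, put
$$r(I):=\Pr(\zeta_I\cdot\theta_I=0)=\frac1q\sum_{\xi\in\Z_q}\prod_{j\in I}g(\xi\theta_j)\ge\max\big\{\rho(\theta_I),1/q\big\}.$$
Build sets $\emptyset=I_0\subset\dots\subset I_s$ by adding at each step an index that makes $r$ as small as possible. Write $r_i=r(I_i)$, $I=I_s$ and $\vartheta=\theta_I$. Choose $\xi\in\Z_q$ with probability proportional to $\prod_{j\in I_i}g(\xi\theta_j)$, and define $|a|_i:=\big(\Ex\sin^2(\pi\xi a/q)\big)^{1/2}$. This function is even and subadditive, and
$$r_{i+1}=(1-\alpha_i/2)\,r_i,\qquad\text{where}\qquad\alpha_i:=\max_{j\notin I_i}|\theta_j|_i^2.$$
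Since $r_s\ge1/q$, we have $\sum_i\alpha_i\le2c_0s$, so at least half of the $\alpha_i$ are at most $4c_0\le1/300$. Moreover
$$\sum_{i<s}\alpha_i\frac{r_s^2}{r_i^2}\le\sum_{i<s}\bigg(\frac{r_s^2}{r_{i+1}^2}-\frac{r_s^2}{r_i^2}\bigg)\le1.$$
We may therefore fix $i<s$ with $\alpha_i\le1/300$ and $\sqrt{\alpha_i}\,r_s/r_i\le\sqrt{2/s}$.

Set $C':=\{a:|a|_i^2\le\alpha_i\}$ and $E:=\{a:|a|_i^2\le1/300\}$. Then $\theta_j\in C'$ for every $j\notin I$. Since $\Pr(\zeta_{I_i}\cdot\theta_{I_i}=a)=r_i(1-2|a|_i^2)$, we have $|E|\,r_i\le1.01$. If the subgroup generated by $C'$ lies in $E$, let $C$ be this subgroup; the container is then full.

Otherwise let $C=C'$. In this case $\alpha_i>0$, and the $h$-fold sumset $hC$ lies in $E$, where $h:=\lfloor(300\alpha_i)^{-1/2}\rfloor\ge1$. As $hC$ is not the whole subgroup, for each $j\le h$ there is an element $a_j$ of word length exactly $j$ with respect to $C$. The sets $a_j+C$ with $3\mid j$ and $0\le j<h$ are disjoint subsets of $hC$. Hence
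$$|C|\rho(\vartheta)\le\frac{3|E|}{h}\,r_s\le105\sqrt{\alpha_i}\,\frac{r_s}{r_i}\le\frac{150}{\sqrt s},$$
and the container is thin.

Let $\cC$ consist of the containers obtained in this way; it remains to prove $(c)$. Given $I$ and $\vartheta$, the set $C$ is determined by $I_i$ and $I_{i+1}$, so there are at most $s2^s$ choices for it. Let $B'$ be a symmetric $s\times s$ matrix whose entries on and above the diagonal are distributed as $\zeta$, and let $k$ be its corank over $\Q$. The torsion of its cokernel has order at most $s^{s/2}$, by Hadamard's inequality. So, by~\eqref{eq:lazy} and Theorem~\ref{thm:LYY},
$$\sum_{\vartheta\in\Z_q^s}\mu(\vartheta)\le\Ex\big|\{\vartheta\in\Z_q^s:B'\vartheta=0\}\big|\le s^{s/2}\,\Ex[q^k]\le2s^{s/2}$$
if $c_0$ is small. Finally, $\binom ns\cdot s2^s\cdot2s^{s/2}\le n^s$.
\end{proof}

We will combine the theorem with the inequality
\begin{equation}\label{eq:expose}
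\Pr(B_n\theta=y)\le\rho(\theta_I)^{n-s}\mu(\theta_I).
\end{equation}
To prove it, reveal the block $I^c\times I^c$, then use the block $I^c\times I$ for the equations outside $I$, and finally use the block $I\times I$ for those in $I$.

For moduli that are too large for Theorem~\ref{thm:containers}, a weaker deterministic bound will suffice.

\begin{lemma}\label{lem:digit}
Let $d\le n$, and let $\theta\in(\R/\Z)^d$ have order $q\ge e^4$. If $x\cdot\theta=0$ for $d$ linearly independent vectors $x\in\{0,1\}^d$, then $\rho(\theta)\le q^{-1/(4\log n)}$.
\end{lemma}

\begin{proof}
Let $j=\lceil2\log_2n\rceil$, and let $x_0,\ldots,x_{j-1}$ be independent and uniform in $\{0,1\}^d$. Then $X=\sum_i2^ix_i$ is uniform in $\{0,\ldots,2^j-1\}^d$, and $X\cdot\theta$ takes some value with probability at least $\rho(\theta)^j$. The given vectors generate a lattice $\Gamma$ with a fundamental domain inside $[0,d]^d$, so each coset of $\Gamma$ has at most $(2^j+d)^d/\det\Gamma$ points in the range of $X$. Each level set of $x\mapsto x\cdot\theta$ consists of $\det\Gamma/q$ cosets. Thus $\rho(\theta)^j\le(1+d2^{-j})^d/q\le e/q\le q^{-3/4}$, and $j\le3\log n$.
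\end{proof}

\section{Applying the container theorem}\label{sec:apply}

\subsection{The distribution of the cokernel}

We first show that, modulo $q$, a new binary row behaves like a uniform one. For primes up to $\exp(cn^{1/4})$, comparisons of this kind were made in~\cite{FJSS}. We write $\Pr^*$ and $\Ex^*$ when $(x,a)$ is uniform in $\Z_q^{n+1}$.

\begin{lemma}\label{lem:step}
Let $q\le e^{\kappa_{1.1}}$ and $J\subset[n]$ with $|J|\ge n/3$. There is a $[0,1]$-valued function $\Delta=\Delta_{q,J}$, with $\Ex\,\Delta(B_n)\le e^{-cn}$, that has the following property. Let $\phi$ be a $[0,1]$-valued function of symmetric matrices over $\Z_q$ that is invariant under congruence. Let $a$ and the entries of $x_J$ be independent uniform bits, and let the other entries of $x$ be arbitrary fixed integers. Then, for every binary $n\times n$ matrix $B$,
$$\big|\Ex\,\phi(B^{x,a})-\Ex^*\phi(B^{x,a})\big|\le\Delta(B).$$
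\end{lemma}

\begin{proof}
Partition $J$ into sets $J'$ and $J''$ of size at least $n/7$. For $y\in\Z_q^n$, put
$$S_B(y):=\sum_{\theta\ne0\,:\,B\theta=y}\ \prod_{j\in J'}|\cos(\pi\theta_j/q)|.$$
We claim that $\Ex\,S_{B_n}(y)\le e^{-cn}$. Apply Theorem~\ref{thm:containers} with $s=\lfloor\kappa_{1.05}\rfloor$, so that $n^s=e^{o(n)}$, and use~\eqref{eq:expose}. A thin container contributes at most $\mu(\vartheta)(150/\sqrt s)^{n-s}$. One with $C=\{0\}$ and $\vartheta\ne0$ contributes at most $\mu(\vartheta)2^{s-n}$. The mean of $|\cos(\pi a/q)|$ over a non-zero subgroup is at most $2^{-1/2}$, so any other container contributes at most $\mu(\vartheta)\,1.01^n\,2^{-(n/7-s)/2}$. The claim follows.

Write $e_q(z)=e^{2\pi iz/q}$, and expand $\phi(B^{x,a})=\sum_{\xi\in\Z_q}f_\xi(x)e_q(\xi a)$, where $|f_\xi|\le1$. Invariance under congruence implies that, for all $t\in\Z_q^n$,
\begin{equation}\label{eq:inv}
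f_\xi(x+Bt)\,e_q\big(\xi(2t\cdot x+t^TBt)\big)=f_\xi(x).
\end{equation}
In particular, the Fourier transform of $f_0$ is supported on the kernel of $B$, so we have $|\Ex f_0-\Ex^*f_0|\le S_B(0)$. The terms with $\xi\ne0$ vanish under $\Ex^*$, and a term with $\xi=q/2$ also vanishes under $\Ex$, because $a$ is a uniform bit.

If $2\xi\ne0$, we decouple as in~\cite{CTV}. Let $w$ be the difference of two independent uniform elements of $\{0,1\}^{J''}$, extended by zeros. By~\eqref{eq:inv}, the Fourier transform of $x\mapsto f_\xi(x+w)\overline{f_\xi(x)}$ is supported on $\{\theta:B\theta=-2\xi w\}$, which does not contain $0$ if $w\ne0$. So, by Cauchy--Schwarz,
$$|\Ex f_\xi|^2\le\Ex_{x_{J'}}\big|\Ex_{x_{J''}}f_\xi\big|^2\le2^{-|J''|}+\Ex_wS_B(-2\xi w).$$
Let $\Delta(B)$ be the sum over $\xi$ of the resulting error bounds, truncated at $1$. Since $q=e^{o(n)}$, the claim and Jensen's inequality complete the proof.
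\end{proof}

For a finite abelian group $U$, set $\pi(U):=|\wedge^2U|/|\Aut U|$. This is multiplicative over Sylow subgroups. If $U$ is an $\ell$-group with $k_e$ cyclic factors of order at least $\ell^e$, then the formula for $|\Aut U|$ in~\cite[II.1.6]{Mac} gives
\begin{equation}\label{eq:pi}
\pi(U)\le2^{k_1}\,\ell^{-\sum_ek_e(k_e+1)/2}.
\end{equation}

\begin{lemma}\label{lem:moment}
If $U$ has exponent $q\le e^{\kappa_{1.2}}$, then $\Pr\big(U\le G(B_n)\big)\le\pi(U)+e^{-cn}$.
\end{lemma}

\begin{proof}
The event is invariant under congruence modulo $q$. Averaging an invariant function over a uniform last row gives an invariant function of the smaller matrix. We may therefore apply Lemma~\ref{lem:step} at the sizes $n-1,\ldots,t$, where $t=\lceil n/3\rceil$, and assume, at a cost of $e^{-cn}$, that all entries outside the leading $t\times t$ block are uniform in $\Z_q$.

The rest is the moment calculation of Wood~\cite{W}. A non-zero kernel vector supported on $[t]$ exists with probability at most $\sum_\ell\ell^{2t-n}\le e^{-cn}$. Otherwise, if $U\le G$, then there are at least $|\Aut U|$ vectors $\chi\in\widehat U^n$ killed by the matrix whose last $n-t$ entries generate the dual group $\widehat U$. For a given such $\chi$, the off-diagonal block satisfies the first $t$ equations with probability $|U|^{-t}$. The lower block acts on the last $n-t$ entries of $\chi$, and this homomorphism from symmetric matrices to $\widehat U^{n-t}$ has cokernel $\wedge^2\widehat U$. The remaining equations thus hold with probability at most $|\wedge^2U|\,|U|^{t-n}$. Now apply Markov's inequality.
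\end{proof}

The number of lines through two points will be bounded by the following function of a finite abelian group. Let $K(G):=\prod_\ell K_\ell$, where
\begin{itemize}
\item $K_\ell=1$ if $G_\ell$ is cyclic;
\item $K_\ell=e_2+1$ if $\ell$ is odd and $G_\ell\cong\Z_{\ell^{e_1}}\times\Z_{\ell^{e_2}}$ with $e_1\ge e_2\ge1$;
\item otherwise, $K_\ell$ is the number of subgroups of $G_\ell$ of rank at most $4$.
\end{itemize}
Write $K(B)=K(G(B))$ if $B$ is invertible, and $K(B)=0$ if not. Recall that an integer is \emph{powerful} if it is divisible by the square of each of its prime factors.

\begin{lemma}\label{lem:sums}
The following sums over isomorphism classes of finite abelian groups converge:
$$\sum_{U=U^\circ}K(U)^{2.15}\,\pi(U)\qquad\text{and}\qquad\sum_{|U|\textup{ powerful}}|U|^{1/3}\,\pi(U).$$
\end{lemma}

\begin{proof}
Both are Euler products. By~\eqref{eq:pi}, the local factors of the second are $1+O(\ell^{-4/3})$. For the first, let $U$ be an $\ell$-group of exponent $\ell^E$, and set $\psi(k):=\max_{0\le j\le4}j(k-j)$. By Birkhoff's formula~\cite{But}, the number of subgroups with $j_e$ cyclic factors of order at least $\ell^e$ is
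$$\prod_e\ell^{j_{e+1}(k_e-j_e)}\binom{k_e-j_{e+1}}{j_e-j_{e+1}}_{\!\ell},$$
which is at most $4^4\ell^{\sum_e\psi(k_e)}$ when $j_1\le4$. There are at most $(E+1)^4$ such sequences $(j_e)$, so
$$K(U)^{2.15}\pi(U)=O\Big(2^{k_1}(E+1)^9\,\ell^{-\sum_e\sigma(k_e)}\Big),\qquad\text{where }\ \sigma(k):=\tbinom{k+1}2-2.15\,\psi(k).$$
The values $\sigma(1),\ldots,\sigma(8)$ are $1$, $0.85$, $1.7$, $1.4$, $2.1$, $1.65$, $2.2$, $1.6$, and $\sigma$ increases quadratically from there. Hence the local sum converges for $\ell=2$, and groups of rank at least $3$ contribute $O(\ell^{-1.4})$. For odd $\ell$, the non-cyclic groups of rank $2$ contribute $O(\ell^{-3})$, directly from~\eqref{eq:pi}.
\end{proof}

If $X\ge2$, a group of powerful order greater than $X^3$, with no prime factor above $X$, has a subgroup of powerful order in $[X,X^3]$. There are at most $X^6$ abelian groups of order at most $X^3$. So the last two lemmas give, for $2\le X\le e^{\kappa_5}$,
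\begin{equation}\label{eq:powerful}
\sum_{|U|\in[X,X^3]\textup{ powerful}}\Pr\big(U\le G(B_n)\big)=O(X^{-1/3}).
\end{equation}

\subsection{Typical matrices}

To treat large primes we follow the corank as rows are added, as in~\cite{NW,OAI}. Say that $\ell$ is \emph{retained at time $t$} if $\ell\mid\det B_t$ and the column appended to $B_t$ lies in the column space of $B_t$ modulo $\ell$. The corank modulo $\ell$ never rises by more than one in a step, and it falls by one if the new column is outside the column space. Working backwards in time, we obtain the following.

\begin{obs}\label{obs:retain}
If $B_n$ has corank at least $2$ modulo $\ell$, and $\ell$ is not retained at any of the times $n-r,\ldots,n-1$, then $B_{n-r}$ has corank at least $r+2$ modulo $\ell$.
\end{obs}

Call a binary matrix $B$ \emph{tame} if it is invertible and $\tau(|\det B|)$, $|G(B)^\circ|$ and $|G(B)_2|$ are all at most $e^{\kappa_{14}}$.

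\begin{lemma}\label{lem:tame}
$B_n$ is tame with probability at least $1-e^{-2\kappa}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:LYY}, we may assume that $B_t$ is invertible for all $n/2\le t\le n$. We also assume the conclusion of Observation~\ref{obs:corank}.

If $\tau(|\det B_n|)>e^{\kappa_{14}}$, then the determinant has at least $\kappa_{15}/2$ distinct prime factors, at least half of which are at most $\exp(2\log^{16}n)$. Choose $j=\lceil3\kappa\rceil$ of these; their product is at most $e^{7\kappa_4}$. Since $\pi(\Z_\ell)=1/(\ell-1)$, Lemma~\ref{lem:moment} bounds the probability of this event by $(O(\log\log n))^j/j!+e^{-cn}\le e^{-3\kappa}$.

Set $X=e^{\kappa_{14}/3}$. If $|G^\circ|$ or $|G_2|$ exceeds $X^3$, then either one of the events in~\eqref{eq:powerful} occurs, or the corank is at least $2$ modulo a prime $\ell>X$. In the latter case $\ell$ is retained at some time $t\ge n/2$, by Observation~\ref{obs:retain}. Given $B_t$ there are at most $n$ candidates for $\ell$, and by Lemma~\ref{lem:digit} each is retained with probability at most $X^{-1/(4\log n)}\le e^{-3\kappa}$.
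\end{proof}

The next property will ensure that distinct points of a line are not parallel. If $B$ has size $n$, call $B^{y,b}$ \emph{clean} if every $t\in\Q^n$ with
$$\|t\|\le e^{\kappa_5},\qquad Bt\in\{0,1\}^{n-1}\times\Z\qquad\text{and}\qquad y\cdot t\in\Z$$
is either zero or a standard basis vector.

\begin{lemma}\label{lem:clean}
$B_{n+1}$ is clean with probability at least $1-2e^{-2\kappa}$.
\end{lemma}

\begin{proof}
Let $t$ be a counterexample, and let $d$ be its order in $G(B_n)$. If $B_n$ is tame, then $G(B_n)$ has at most $e^{2\kappa_{14}}$ cyclic subgroups. By Lemma~\ref{lem:digit}, the probability that $y$ annihilates one of order greater than $e^{\kappa_5}$ is then at most $e^{2\kappa_{14}-\kappa_6/4}$.

Suppose that $d\le e^{\kappa_5}$. Fix a prime $q\in[e^{3\kappa_5},2e^{3\kappa_5}]$, and set $\theta=dt\bmod q$. Note that $d$ and $\theta$ determine $t$. Apply Theorem~\ref{thm:containers} with $s=\lfloor\kappa_2\rfloor$. The entries of $dt$ are at most $e^{2\kappa_5}$ in absolute value, so $\rho(\theta_I)>2/q$ for every $I$. The container of $\theta$ is therefore thin, or has $C=\{0\}$.

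Given $d$, there are at most $2^nq$ allowed values of $B_n\theta$, so thin containers contribute at most $n^{-n/3}$, by~\eqref{eq:expose}. If $C=\{0\}$, then the rows in $I$ satisfy their conditions with probability at most $2^sq\,\mu(\vartheta)$. Each row $x$ outside $I\cup\{n\}$ independently satisfies $x\cdot t\in\{0,1\}$ with probability at most $3/4$. Indeed, if $t$ has two non-zero entries, then varying those two entries of $x$ gives at least three values of $x\cdot t$; and if $t$ has just one, then that entry is not $1$. These containers contribute at most $e^{o(n)}(3/4)^n$ in total.
\end{proof}

\subsection{Square factors of the determinant}

We can now prove the estimate used in the incidence argument.

\begin{lemma}\label{lem:F}
There is a function $F\ge0$ with $\Ex\big[F(B_n)^{2.1}\big]=O(1)$ and the following property. Let $B$ be a tame $n\times n$ matrix, and let $p\le e^{10\kappa}$ be either $1$ or a prime that does not divide $\det B$. Let $w\in\R^{n-1}$ and $R\ge1$ satisfy $R+\|w\|\le e^{3\kappa}$. If $(x,a)$ is uniform in $\{0,1\}^{n-1}\times\{0,1\}$ and $B'_h:=B^{(x,h),a}$, then
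$$\Ex\sum_{h\in\Z\,:\,|h-w\cdot x|\le R}K(B'_h)\cdot\one\big[\,p^2\mid\det B'_h\,\big]\le F(B)\cdot\frac{R+\|w\|}{p^2}.$$
\end{lemma}

\begin{proof}
We may assume that $|h|\le e^{4\kappa}$ and that $B'_h$ is invertible. Write $G=G(B)$ and $G'=G(B'_h)$. The elements of $G'$ with last coordinate zero form a subgroup with cyclic quotient, which is the annihilator of $(x,h)$ in $G$. Hence $|G'|/d_1(G')$ divides $|G|$, and $\rk G'_\ell\le\rk G_\ell+1$.

\medskip\noindent\textbf{Claim 1:} $K(G')\le e^{\kappa_{12}}$.

\begin{proof}[Proof of Claim 1]
The odd primes with $\rk G'_\ell\le2$ contribute at most $\tau(|G|)$. Any other prime is $2$ or divides $|G^\circ|$, so there are at most $\kappa_{14}+1$ of them. A group $\Z_{\ell^e}\times U$ has at most $(e+1)|U|$ cyclic subgroups, so for these primes $K_\ell\le(n^2|G_\ell|)^4$. The claim follows since $B$ is tame.
\end{proof}

Split $[n-1]$ into halves $J_1$ and $J_2$. Let $\Delta$ be the maximum of $\Delta_{q,J_i}(B)$ over $q\le e^{4\kappa_5}$ and $i\in\{1,2\}$, so that $\Ex\,\Delta\le e^{-cn}$. For a group $U$, let $P_U=P_U(B)$ be the probability that $U$ embeds in the group of a uniform extension of $B$ modulo $|U|$. By Lemma~\ref{lem:step}, if $|U|\le e^{3\kappa_5}$ then $\Ex P_U\le\Pr\big(U\le G(B_{n+1})\big)+e^{-cn}$. Call $B'_h$ \emph{wild} if $|(G')^\circ|>e^{3\kappa_5}$.

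\medskip\noindent\textbf{Claim 2:} There is a function $\eta\le1$, with $\Ex\,\eta(B_n)\le e^{-\kappa_7}$, such that for each $h$ the matrix $B'_h$ is wild with probability at most $\eta(B)$.

\begin{proof}[Proof of Claim 2]
If $G'_\ell$ is non-cyclic for some $\ell>e^{\kappa_5}$, then $(x,h)$ annihilates the unique subgroup of order $\ell$ in $G$. Fixing one coordinate at most doubles $\rho$, so by Lemma~\ref{lem:digit} this has probability at most $2ne^{-\kappa_6/4}$. Otherwise, a wild $G'$ has a subgroup $U$ of powerful order in $[e^{\kappa_5},e^{3\kappa_5}]$. This has probability at most $\sum_U(P_U+\Delta)$, and we apply~\eqref{eq:powerful}.
\end{proof}

\noindent\textbf{Claim 3:} There is a function $F_0$, with $\Ex\big[F_0(B_n)^{2.1}\big]=O(1)$, such that
$$\Ex\Big[K(B'_h)\cdot\one\big[\,p^2\mid\det B'_h\text{ and $B'_h$ is not wild}\,\big]\ \Big|\ x_{J_i}\Big]\le F_0(B)/p^2$$
for every $h$, each $i\in\{1,2\}$, and every value of $x_{J_i}$.

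\begin{proof}[Proof of Claim 3]
Let $\Sigma_t$ be the sum of $P_U$ over the groups $U=U^\circ$ with $|U|\le e^{3\kappa_5}$ and $K(U)\ge t$. By Lemmas~\ref{lem:moment} and~\ref{lem:sums}, we have $\Ex\,\Sigma_t=O(t^{-2.15})$ for $1\le t\le e^{\kappa_{12}}$.

Since $p$ is coprime to $\det B$, the order of $(G')^\circ$ is coprime to $p$. For a uniform extension of $B$, the determinant is divisible by $p^2$ with probability $p^{-2}$, independently of the matrix modulo any integer coprime to $p$. Apply Lemma~\ref{lem:step} with $J=J_{3-i}$. The conditional probability that $K(B'_h)\ge t$, that $p^2\mid\det B'_h$, and that $B'_h$ is not wild, is then at most $p^{-2}\min\{1,\Sigma_t\}+e^{6\kappa_5}\Delta$. By Claim~1 we may take
$$F_0:=\sum_t2t\big(\min\{1,\Sigma_t\}+e^{7\kappa_5}\Delta\big),$$
where $t$ runs over the powers of two up to $e^{\kappa_{12}}$. The $L^{2.1}$-norm of $F_0$ is $O\big(\sum_tt^{1-2.15/2.1}\big)=O(1)$.
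\end{proof}

If $|h-\Ex[w\cdot x]|>R+2j\|w\|$ and $|h-w\cdot x|\le R$, then one of the sums $w_{J_i}\cdot x_{J_i}$ is more than $j\|w\|$ from its mean. By Hoeffding's inequality, each does so with probability at most $2e^{-2j^2}$. Summing Claim~3 over $h$, the matrices that are not wild contribute $O\big(F_0(B)(R+\|w\|)/p^2\big)$. By Claims~1 and~2, the wild ones contribute at most $e^{2\kappa_{12}}\eta(B)/p^2$, and $e^{2\kappa_{12}}\eta$ has $L^{2.1}$-norm $o(1)$.
\end{proof}

\section{A rough bound on the number of extensions}\label{sec:coarse}

In this section we prove Lemma~\ref{lem:coarse}. As in~\cite{OAI}, we split $\cS(B)$ according to the pairing, and bound each part using the geometry of numbers. Here condition~(G2) removes the cost of the Sylow subgroups of rank at least $3$. We also need additional arguments to get from $o(n)$ down to $\kappa$.

\begin{lemma}\label{lem:plane}
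Let $\ell$ be odd, and let $G\cong\Z_{\ell^{e_1}}\times\Z_{\ell^{e_2}}$, with $e_1\ge e_2\ge0$, carry a non-degenerate symmetric pairing. Then $G$ has at most $e_2+1$ maximal isotropic subgroups.
\end{lemma}

\begin{proof}
The pairing can be diagonalised, so it comes from an $\ell$-adic lattice $\Gamma$ with quadratic form $u_1\ell^{e_1}s^2+u_2\ell^{e_2}t^2$, where $u_1,u_2$ are units. We count the maximal integral lattices containing $\Gamma$. If the form is anisotropic, there is only one~\cite[91:1]{OM}. Otherwise it is a product $\xi\eta$ of linear forms. By Gauss's lemma, every integral lattice lies in one of the integral lattices
$$\big\{\operatorname{ord}_\ell\xi\ge j,\ \operatorname{ord}_\ell\eta\ge-j\big\},\qquad j\in\Z,$$
and the least valuations of $\xi$ and $\eta$ on $\Gamma$ add up to $e_2$. So $e_2+1$ of these lattices contain $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:classes}
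Let $B$ be an invertible binary matrix of size $n-1$, with corank at most $n^{0.6}$ modulo every prime. The image of $B^{-1}\cS(B)$ in $G(B)$ can be covered by $\tau(d_2)\exp(5n^{0.99})$ cosets of isotropic subgroups.
\end{lemma}

\begin{proof}
Let $x\in\cS(B)$, and let $v,\gamma,v',v''$ come from the corresponding singular matrix and its last index. Then $\theta=B^{-1}x$ has order $|v_n|$ in $G=G(B)$, and pairs to zero with itself. Together with a generator of the cyclic group $G/\theta^\perp$, it generates a subgroup of order divisible by $v_n^2$. So $v_n^2\mid d_1d_2$. Since $|G|=|\gamma|v_n^2$, it follows that $d_3d_4\cdots$ divides $\gamma$.

Fix the values of $v'$ and $b=\gamma[v'']$. We cover the possible components $\theta_\ell$ one prime at a time. Let $\ell^{e_2}$ and $b_\ell$ be the $\ell$-parts of $d_2$ and $b$. If $\ell\nmid v''$, then $\theta_\ell$ lies in the $v'$-torsion $G_\ell[v']$.

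If $\ell\mid v''$, then $\ell$ is odd. We can therefore write $G_\ell$ as an orthogonal sum $G'\oplus G''$, where $G'$ consists of the two largest cyclic factors and $|G''|\le b_\ell$. If $d$ is the exponent of $G''$, then $d\theta_\ell$ lies in one of the at most $e_2+1$ maximal isotropic subgroups $U$ of $G'$. Given $U$, this confines $\theta_\ell$ to at most $|G_\ell[d]|\le b_\ell^3$ cosets of $U$, one of which is $U$ itself.

In all, $(e_2+1)\,b_\ell^3\,|G_\ell[v']|$ cosets suffice at $\ell$. Distinct Sylow subgroups are orthogonal, so $\tau(d_2)\,b^3\,(v')^{n^{0.6}}$ cosets suffice in $G$. Now sum over $v'$ and $b$.
\end{proof}

\begin{lemma}\label{lem:static}
With probability at least $1-4^{-n}$, either $B=B_n$ is singular or the following holds. Suppose that $\cX\subset\{0,1\}^n$, that $\|B^{-1}x\|\le n$ for all $x\in\cX$, and that $B^{-1}\cX$ lies in a coset of an isotropic subgroup. Then $|\cX|\le e^{\kappa_{21}}$.
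\end{lemma}

\begin{proof}
We may assume that $B$ has at most $n^{0.8}$ eigenvalues in $[-n^{1/4},n^{1/4}]$, at a cost of $\exp(-cn^{1.1})$. Indeed, $-2B$ is a rank-one perturbation of a copy of $M_n$. Let $f(z)=\max\{0,2-|z|/(2n^{1/4})\}$. The trace of $f(M_n)$ has mean $O(n^{3/4})$, by Theorem~\ref{thm:spec}$(b)$. It is a difference of convex $O(n^{1/4})$-Lipschitz functions of the entries, so Talagrand's inequality applies, as in~\cite{GZ}.

Suppose that $|\cX|>e^{\kappa_{21}}$. Let $\Gamma$ be the lattice generated by $\cX-\cX$, with the norm given by $\|x\|_B^2=\|x\|^2+\|B^{-1}x\|^2/n$. The form $B^{-1}$ is integer-valued on $\Gamma$. Set $\lambda=(\log n)^{13}$, and choose a sublattice $\Gamma_0$ that minimises $\det\Gamma_0/\lambda^{\rk\Gamma_0}$. Let $W$ be its span, and $d$ its rank.

By minimality, $\Gamma_0$ is primitive, the sublattices of $\Gamma/\Gamma_0$ of rank $j$ have covolume at least $\lambda^j$, and the quotients of $\Gamma_0$ of rank $j$ have covolume at most $\lambda^j$. Elements of $\cX-\cX$ have norm at most $\sqrt{5n}$. So, by Theorem~\ref{thm:RS}, the set $\cX$ meets $e^{O(\kappa_{24})}$ translates of $W$. Each contains at most $2^d$ points of $\{0,1\}^n$, and hence $d\ge\kappa_{21}$.

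\medskip\noindent\textbf{Claim 1:} The form $B^{-1}$ has rank $r\le4n^{0.8}$ on $W$.

\begin{proof}[Proof of Claim 1]
The quotient of $\Gamma_0$ by the radical has covolume at most $\lambda^r$, and its Gram determinant for $B^{-1}$ is a non-zero integer. Relative to $\|\cdot\|_B$, the singular values of the form are all at most $\sqrt n$, and all but $n^{0.8}$ of them are at most $n^{-1/4}$. Hence $1\le\lambda^{2r}n^{-r/4}n^{3n^{0.8}/4}$.
\end{proof}

\noindent\textbf{Claim 2:} There is a list of $e^{o(nd)}$ subspaces, depending only on $n$ and $d$, that contains a space $W'$ with $d(W,W')\le d/10$.

\begin{proof}[Proof of Claim 2]
The height of $W$ is at most $\lambda^d$, so for $d\ge n/(\log\log n)^2$ we can use Theorem~\ref{thm:OAI}$(a)$. For smaller $d$ we count the spaces $W$ themselves.

Let $\Lambda$ be the dual of $W\cap\Z^n$. It is contained in the dual of $\Gamma_0$, and $\|\cdot\|\le\|\cdot\|_B$, so its sublattices of rank $j$ have Euclidean covolume at least $\lambda^{-j}$. The coordinate functionals $f_1,\ldots,f_n$ on $W$ lie in $\Lambda$ and have norm at most $1$. Take $d$ of them of maximal volume as a basis. In these coordinates $f_j\in[-1,1]^d$, the vectors $f_j$ determine $W$, and $\Lambda$ contains $\Z^d$ with index at most $\lambda^d$. There are at most $k^d$ superlattices of index $k$, so there are at most $\lambda^{d(d+1)}$ choices for $\Lambda$.

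Put $S_I=\sum_{i\in I}f_if_i^T$, and choose $I$ of size $2d$ maximising $\det S_I$. There are at most $2^n(3\lambda)^{2d^2}$ choices for $I$ and $(f_i)_{i\in I}$. If $j\notin I$ and $S=S_{I\cup\{j\}}$, then the $2d+1$ numbers $f_i^TS^{-1}f_i$ add up to $d$. Deleting the smallest, we see that $\det S\le2\det S_I$, that is, $f_j^TS_I^{-1}f_j\le1$. The norm defined by $S_I^{-1}$ dominates the Euclidean norm, which is defined by $S_{[n]}^{-1}$. So Theorem~\ref{thm:RS} leaves $\exp\big(O(\lambda^2\log^2n)\big)$ choices for each $f_j$. The total number of choices is $\exp\big(O(d^2\log\log n+n\log^{28}n)\big)=e^{o(nd)}$.
\end{proof}

By the two claims, the radical of $B^{-1}$ on $W'$ has dimension at least $0.9d-(r+0.2d)\ge d/2$. Its image under $B^{-1}$ is the radical of $B$ on $(W')^\perp$. In particular, $\dim(W')^\perp\ge\max\{d/2,n-1.1d\}\ge n/4$.

Fix $W'$, and write $(W')^\perp$ as a graph over a set $J$ of coordinates. The matrix of the form $B$ on this space is $B_{J\times J}$ plus a function of the other entries of $B$. By Theorem~\ref{thm:LYY}, it has corank at least $d/2$ with probability at most $e^{-cnd}$. Sum over the list, and over $d\ge\kappa_{21}$.
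\end{proof}

It remains to control $\tau(d_2)$ in the range where Theorem~\ref{thm:OAI}$(b)$ gives no information.

\begin{lemma}\label{lem:tau}
There is $c_1>0$ such that, for $\kappa/2\le j\le c_1n$, the probability that $B_n$ is invertible and $\tau(d_2)\ge e^j$ is at most $e^{-2j}$.
\end{lemma}

\begin{proof}
We claim that, with probability $1-e^{-cn}$, every $\theta\in G(B_n)$ of order $q\le e^{cn}$ satisfies $\rho(\theta)\le2/q$. Apply Theorem~\ref{thm:containers} with $s=\lfloor n/100\rfloor$. By~\eqref{eq:expose}, thin containers contribute at most $n^{-n/3}$. A full container with $C=\Z_q$ gives the required bound. If $C$ is a proper subgroup, then the columns in $I$ are dependent modulo a prime factor of $q$. For a given prime this has probability at most $\binom nss2^{2s-n}$, since a subspace of dimension $s$ contains at most $2^s$ vectors with entries in $\{0,1\}$. This proves the claim.

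If $\tau(d_2)\ge e^j$ and $d_2$ has $k$ distinct prime factors, then $\big(1+(n\log_2n)/k\big)^k\ge e^j$, so $k\ge j/(30\log\log n)$. At most $\sqrt n\log n$ of these primes exceed $e^{\sqrt n}$. The others have product at least $\lfloor k/2\rfloor!\ge\exp(j\log^{0.9}n)$. Apply Observation~\ref{obs:retain} to each of them, with $r=\lceil\log^{0.7}n\rceil$. One of the following must occur.

\smallskip
$(i)$ There is a squarefree $q$, with $j\le\log q\cdot\log^{1.3}n\le2j$, such that $\Z_q^r\le G(B_{n-r})$. Since $\pi(\Z_q^r)\le q^{-r(r-1)/2}$, Lemma~\ref{lem:moment} bounds the probability of this by $e^{-3j}+e^{-cn}$.

\smallskip
$(ii)$ There are a time $t\ge n-r$ and a squarefree $q\in[e^{8j},e^{9j}]$ all of whose prime factors are retained at time $t$. We may assume that $B_t$ is invertible and satisfies the claim. The integer $q$ has $O(j/\log n)$ prime factors, chosen from at most $n$, so given $B_t$ there are $e^{o(j)}$ candidates for it. Each succeeds with probability at most $2/q$. The total is again at most $e^{-3j}+e^{-cn}$.
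\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
By~(G1), every $x\in\cS(B)$ satisfies $\|B^{-1}x\|\le\sqrt n/\varepsilon_0\le n$. Observation~\ref{obs:corank} and Lemmas~\ref{lem:classes} and~\ref{lem:static} therefore give $|\cS(B)|\le\tau(d_2)e^{\kappa/4}$ outside an event of probability $O(4^{-n})$. That event contributes $o(1)$.

The primes up to $n^{0.9}$ contribute a factor of $e^{o(n)}$ to $\tau(d_2)$. Since $e+1\le2^e$ and $(7/5)\cdot0.9>5/4$, Theorem~\ref{thm:OAI}$(b)$ gives $\Ex\big[\tau(d_2)^{5/4}\big]\le e^{o(n)}$, the expectation being restricted to invertible $B$. Combining this with Lemma~\ref{lem:tau},
$$\Ex\Big[\tau(d_2)\cdot\one\big[\tau(d_2)\ge e^{\kappa/2}\big]\Big]\le O(e^{-\kappa/2})+e^{o(n)-c_1n/4},$$
and the lemma follows.
\end{proof}

\section{Counting collinear triples}\label{sec:count}

We now prove Lemma~\ref{lem:count}. Let $A$ be a binary $n\times n$ matrix of corank one whose last three indices are good, and let $A_t$ be its leading $t\times t$ block. Call $A$ a \emph{triangle} if the following hold after every permutation of the last three indices:
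\begin{itemize}
\item[(T1)] $A_{n-1}$ is clean and $|\cS(A_{n-1})|\le e^\kappa$;
\item[(T2)] $A_{n-2}$ is tame, and $A_{n-2}$ and $A_{n-3}$ have inverses of norm at most $e^{2\kappa}$.
\end{itemize}
With $P=(-\one\ \ \mathrm{Id})$, the inverse of the matrix in~\eqref{eq:binary} is
\begin{equation}\label{eq:inverse}
\widetilde M^{-1}=\operatorname{diag}(1,0,\ldots,0)-\tfrac12P^TB_n^{-1}P.
\end{equation}
Thus $\|B_n^{-1}\|\le2\|\widetilde M^{-1}\|$, and Theorem~\ref{thm:spec}$(a)$ gives
\begin{equation}\label{eq:tail}
\Pr\big(B_n\text{ is singular or }\|B_n^{-1}\|\ge t\big)=O(\sqrt n/t)\qquad\text{for }0<t\le e^{5\kappa}.
\end{equation}
Let $T(D)$ be the number of triangles with $A_{n-3}=D$, and set $N=2^{n-2}$. By~\eqref{eq:tail} and Lemmas~\ref{lem:coarse},~\ref{lem:tame} and~\ref{lem:clean},
\begin{equation}\label{eq:beta}
\beta_n\le\frac{\Ex\,T(B_{n-3})}{8N^3}+O(2^{-n}).
\end{equation}
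Fix $D$ with $\|D^{-1}\|\le e^{2\kappa}$, and set $H:=1+n\|D^{-1}\|$.

\subsection{Lines and boxes}

Let $V$ be a non-degenerate rational quadratic space of dimension $n-1$, with marked vectors $e_1,\ldots,e_{n-3}$ whose Gram matrix is $D$. Isomorphisms are required to respect the marked vectors. Let $L_0$ be the lattice that they generate, and $V_0$ its span. A \emph{line} is a lattice $L$ of full rank in $V$, containing $L_0$, that is maximal subject to two conditions: the inner product is integer-valued on $L$, and $L/L_0$ can be generated by four elements.

A \emph{point} of $L$ is a vector $u\in L$ such that
$$x_u:=\big(\langle u,e_i\rangle\big)_i\in\{0,1\}^{n-3}\qquad\text{and}\qquad a_u:=\langle u,u\rangle\in\{0,1\}.$$
Its \emph{type} is $(x_u,a_u)$; there are $N$ types. Let $D_u$ and $D_{u,u'}$ be the Gram matrices of the marked vectors followed by $u$, and by $u,u'$, respectively. The projections of two points to the plane $V_0^\perp$ have inner product
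$$Q(u,u'):=\langle u,u'\rangle-x_u^TD^{-1}x_{u'}.$$
The number $Q(u):=Q(u,u)$ depends only on the type of $u$, and $|Q(u)|\le H$. If $D_u$ is invertible then $Q(u)\ne0$, and we set
$$\delta(u):=\log\big(3H/|Q(u)|\big)\ge1.$$

We cut each line into bounded pieces. If the plane $V_0^\perp$ is definite, then the line is a single \emph{box}. Its automorphisms act faithfully on the lattice $L\cap V_0^\perp$ of rank two, so there are at most $12$ of them.

If the plane is indefinite, choose real coordinates on it with $Q=\xi\eta$, and consider the regions
$$\big\{\,e^{\varphi}|\xi|\le10\sqrt H,\ \ e^{-\varphi}|\eta|\le10\sqrt H\,\big\},\qquad\varphi\in\R.$$
Automorphisms of $L$ act on $\varphi$ by reflections and translations. The length $t$ of a translation satisfies $2\cosh t\in\Z$, so $t=0$ or $t>0.9$. Hence, for each isomorphism class of lines, we can choose an invariant arithmetic progression in $\R$ with step between $0.4$ and $1$. A \emph{box} is a line together with a region whose parameter lies in this progression. It has at most four automorphisms, and its points are the points of $L$ that project into the region.

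Choose one box from each isomorphism class. Sums over boxes refer to these representatives.

\begin{lemma}\label{lem:boxes}
Every triangle with $A_{n-3}=D$ is the Gram matrix of the marked vectors and three points of some box. If $B'$ is invertible, then the number of boxes with an ordered pair of points $(u,u')$ such that $D_{u,u'}=B'$ and $D_u$ is invertible, counted once for each pair, is $O\big(\delta(u)K(B')\big)$.
\end{lemma}

\begin{proof}
A triangle $A$ with primitive kernel vector $v$ defines an integral form on $\Z^n/\Z v$. The quotient of this lattice by $L_0$ has three generators, so the lattice lies in a line. The last three basis vectors are points, and $|Q(u,u')|\le H$ for any two of them. In the indefinite case, the numbers $\xi\eta'$ and $\xi'\eta$ have sum at most $2H$ and product at most $H^2$ in absolute value, so $|\xi\eta'|\le3H$. Thus $\max|\xi|\cdot\max|\eta|\le3H$, where the maxima are over the three points, and these points lie in a common box.

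For the second statement, identify $V$ with $\Q^{n-1}$, with the form $B'$. A line containing $\Z^{n-1}$ corresponds to an isotropic subgroup $U$ of $G(B')$ of rank at most $4$. The conditions defining a line can be checked separately at each prime. If $\rk G(B')_\ell\le2$, then the condition on generators is automatic at $\ell$, so $U_\ell$ is a maximal isotropic subgroup. By Lemma~\ref{lem:plane}, there are thus at most $K(B')$ such lines. In each, $u$ lies in $O(\delta(u))$ boxes. Each of these has at most $12$ isomorphisms to its representative.
\end{proof}

Fix a box. Let $\cT$ be the set of unordered triples of its points that give triangles. The \emph{vertices} and \emph{edges} of the box are the points and pairs contained in a triple of $\cT$.

\begin{lemma}\label{lem:position}
Each edge lies in at most $e^\kappa$ triples. If $u$ and $u'$ complete the same edge to triples, then $|\langle u,u'\rangle|\le n/\varepsilon_0$. Any two distinct vertices are linearly independent modulo $V_0$.
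\end{lemma}

\begin{proof}
An edge and the marked vectors form a basis of $V$, with Gram matrix $B$, say. A point $u$ completing the edge is determined by its vector $x\in\cS(B)$ of inner products with this basis. The first statement therefore follows from~(T1). The second follows from~(G1), since $|\langle u,u'\rangle|\le\sqrt n\,\|B^{-1}x\|$.

No vertex lies in $V_0$. Suppose that $u$ and $u'$ are vertices with $u'\in V_0+\Q u$, and let $t$ be the coordinate vector of $u'$ in the basis $e_1,\ldots,e_{n-3},u$. Its last entry is non-zero. Since $Q(u,u')^2=Q(u)Q(u')$, we have $|\langle u,u'\rangle|\le2H$. Thus
$$D_ut=\big(x_{u'},\langle u,u'\rangle\big)\in\{0,1\}^{n-3}\times\Z,$$
and $\|t\|\le e^{5\kappa}$ by~(T2). Choose an edge $\{u,z\}$. The inner product $\langle z,u'\rangle$ is an integer and $D_{u,z}$ is clean, so $t$ is the last standard basis vector. That is, $u'=u$.
\end{proof}

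\subsection{Collisions modulo a prime}

Call a point $u$ \emph{flat} if $\delta(u)>\log^2n$. Define
$$R(u):=\begin{cases}100H&\text{if $u$ is flat,}\\1+2|Q(u)|&\text{otherwise,}\end{cases}\qquad\text{and}\qquad W(u):=R(u)+\|D^{-1}x_u\|.$$
For a prime $p$, a \emph{$p$-collision} is an ordered pair of distinct vertices $(u,u')$ such that
$$p\nmid\det D_u\qquad\text{and}\qquad p^2\mid\det D_{u,u'}.$$
By Lemma~\ref{lem:position}, the second determinant is non-zero. Let $Y_p$ count the $p$-collisions with $|\langle u,u'\rangle|\le n/\varepsilon_0$, and let $Z_p$ count those with $|Q(u,u')|\le R(u)$. Write $\Ex_m$ for the average over primes $p\in[m/200,m/100]$, and set
$$Y:=\sum_mm^2\,\Ex_m[Y_p]\qquad\text{and}\qquad Z:=\sum_mm^2\,\Ex_m[Z_p],$$
where $m$ runs over the powers of two in $[n^{1.4},e^{10\kappa}]$.

The count $Z$ alone would not suffice, because $W$ is proportional to $\|D^{-1}\|$ when $D$ is nearly singular, and this norm has a heavy tail. The next lemma uses $Y$ to replace $W$ by its square root.

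\begin{lemma}\label{lem:incidence}
A box with $E$ edges satisfies
$$|\cT|\le2n^{3/2}E+(\log n)^7\sqrt{YZ}+e^{-8\kappa}Z.$$
\end{lemma}

\begin{proof}
Given $p$, reduce $L/(L\cap V_0)\cong\Z^2$ modulo $p$, and colour each vertex by one of the $p+1$ one-dimensional subspaces that contains its image. Two distinct vertices of the same colour generate, with $L_0$, a sublattice of $L$ of finite index divisible by $p$. Since $L$ is integral, this gives $p^2\mid\det D_{u,u'}$.

Call $u$ \emph{$p$-bad} if $p\mid\det D_u$. A vertex is $p$-bad for at most $n$ primes, and hence for an $o(1)$ fraction of the primes in each of our averages.

Let $m_0\in[n^{3/2},2n^{3/2})$ be a power of two. For each power of two $m\ge m_0$, form $\cT_m$ from $\cT$ by repeatedly deleting all triples through any edge that lies in fewer than $m$ of the remaining triples. Let $E_m$ be the number of edges covered by $\cT_m$. Then $E_m=0$ for $m>e^\kappa$, and
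\begin{equation}\label{eq:cores}
|\cT|\le m_0E+\sum_{m\ge m_0}2mE_m.
\end{equation}

\noindent\textbf{Claim:} $m^2\sqrt{E_m}\le2Y$ for each $m\ge m_0$.

\begin{proof}[Proof of Claim]
For at least half of the primes $p\in[m/200,m/100]$, at most $E_m/4$ edges of $\cT_m$ meet a $p$-bad vertex. Fix such a prime. Join two vertices that are not $p$-bad if they have the same colour and $|\langle u,u'\rangle|\le n/\varepsilon_0$. Take a maximal matching in this graph, and let $X$ be the set of unmatched vertices that are not $p$-bad.

By Lemma~\ref{lem:position}, each edge is completed to a triple by at most $p+1$ members of $X$. So at most $(p+1)E_m$ triples of $\cT_m$ meet $X$. Every edge of $\cT_m$ lies in at least $m$ of its triples, so at most $3(p+1)E_m/m\le E_m/4$ of these edges meet $X$. Thus at least $E_m/2$ edges have both ends matched. There are therefore at least $\sqrt{E_m}$ matched vertices, and $Y_p\ge\sqrt{E_m}$.
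\end{proof}

Let $k$ be the number of vertices. We may assume that $k\ge m_0$, since otherwise every $E_m$ is zero. The claim gives
\begin{equation}\label{eq:interp}
\sum_{m\ge m_0}mE_m\le\sum_{m\ge m_0}\min\big\{mk^2,\,4Y^2m^{-3}\big\}=O\big(\sqrt{Yk^3}\,\big).
\end{equation}

To bound $k$, we partition the vertices into $O(\log^4n)$ cells. The flat vertices form one cell. The others are classified by the dyadic ranges of $|\xi|$ and $|\eta|$ in the indefinite case, and by that of $|Q(u)|$ in the definite case. Any two vertices in a cell satisfy $|Q(u,u')|\le R(u)$.

Let $k'$ be the size of the largest cell, and let $m$ be the largest power of two that is at most $\min\{k',e^{10\kappa}\}$. Then $m\ge n^{1.4}$. For at least half of the primes $p\in[m/200,m/100]$, at least $k'/2$ vertices of the cell are not $p$-bad, in which case
$$Z_p\ge\frac{(k'/2)^2}{p+1}-k'\ge\frac{(k')^2}{m}$$
by convexity. Hence $Z\ge m(k')^2/2$. If $k'\le e^{10\kappa}$, this gives $k^3=O(Z\log^{12}n)$, and the lemma follows from~\eqref{eq:cores} and~\eqref{eq:interp}. Otherwise, $|\cT|\le e^\kappa k^2\le e^{-8\kappa}Z$.
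\end{proof}

\subsection{Summing over boxes}

From now on $D=B_{n-3}$ is random, and $\Ex_u$ denotes the average over the $N$ types, so that $D_u$ is distributed as $B_{n-2}$. We redefine $\delta(u)$ and $W(u)$ to be zero unless $D$ and $D_u$ have inverses of norm at most $e^{2\kappa}$. In particular, $W(u)\le e^{3\kappa}$. Set
$$\Phi(D):=\Big(\Ex_u\big[\delta(u)^2F(D_u)^2\big]\Big)^{1/2}\qquad\text{and}\qquad\Lambda(D):=\Big(\Ex_u\big[W(u)^2\big]\Big)^{1/2},$$
where $F$ is the function from Lemma~\ref{lem:F}.

\begin{lemma}\label{lem:weights}
We have $\Ex\big[\Phi^{2.05}\big]\le n^{o(1)}$, and $\Ex\big[\Lambda^b\big]\le n^{b/2+o(1)}$ for each fixed $b\in(0,1)$.
\end{lemma}

\begin{proof}
The last diagonal entry of $D_u^{-1}$ is $1/Q(u)$, so $\delta(u)\le\log(3H\|D_u^{-1}\|)$. By~\eqref{eq:tail}, it follows that $\Pr(\delta(u)\ge t)\le n^{O(1)}e^{-t/2}$. Every fixed moment of $\delta(u)$ is therefore $n^{o(1)}$. The first bound now follows from Lemma~\ref{lem:F}, using the inequalities of Jensen and H\"older.

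A type is flat with probability $n^{-\omega(1)}$. On the event $\|D^{-1}\|\le e^{2\kappa}$, the moments of $H$ of order less than one are $n^{O(1)}$, by~\eqref{eq:tail}. So flat types contribute $o(1)$ to $\Ex[\Lambda^b]$, by H\"older's inequality.

For the other types, let $\widetilde M$ be the matrix~\eqref{eq:binary} built from $D$, and put $z=(1,\one-2x_u)$. Up to an overall sign, $z$ is a uniform sign vector. By~\eqref{eq:inverse},
$$\|D^{-1}x_u\|\le\|\widetilde M^{-1}z\|\qquad\text{and}\qquad z^T\widetilde M^{-1}z=1-2x_u^TD^{-1}x_u.$$
These types therefore contribute $O(1+S)$ to $\Lambda$, where $S$ is the sum of the singular values of $\widetilde M^{-1}$. We always have $S\le n\|\widetilde M^{-1}\|\le nH$. By Theorem~\ref{thm:spec}$(b)$, for each fixed $\varepsilon>0$ we also have $S\le n^\varepsilon\big(\|\widetilde M^{-1}\|+\sqrt n\big)$ with probability $1-n^{-\omega(1)}$. Theorem~\ref{thm:spec}$(a)$ and H\"older's inequality now give the second bound.
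\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Fix $D$. The matrix $D_{u,u'}$ is determined by the types of $u$ and $u'$ and the integer $h=\langle u,u'\rangle$. If $u$ is a vertex, then $D_u$ is tame. So we can sum over boxes using Lemma~\ref{lem:boxes}, and then over $h$ and the type of $u'$ using Lemma~\ref{lem:F}, with $B=D_u$.

For edges we take $p=1$, $w=0$ and $R=1$. For $Y_p$ we take $w=0$ and $R=n/\varepsilon_0$. For $Z_p$ we take $w=D^{-1}x_u$ and $R=R(u)$. The sums defining $Y$ and $Z$ have at most $n$ terms, and $m^2/p^2=O(1)$ in each. By Cauchy--Schwarz over the type of $u$, we obtain
$$\sum_{\text{boxes}}E=O(N^2\Phi),\qquad\sum_{\text{boxes}}Y=O(n^2N^2\Phi)\qquad\text{and}\qquad\sum_{\text{boxes}}Z=O(nN^2\Phi\Lambda).$$
By Lemma~\ref{lem:boxes}, we have $T(D)\le6\sum_{\text{boxes}}|\cT|$. Apply Lemma~\ref{lem:incidence} and Cauchy--Schwarz over boxes. Since $\Lambda\le e^{3\kappa}$, this gives
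$$T(D)\le n^{3/2+o(1)}N^2\,\Phi\cdot\big(1+\sqrt\Lambda\big).$$
Finally, use H\"older's inequality with exponents $41/20$ and $41/21$, and Lemma~\ref{lem:weights} with $b=41/42$. We obtain $\Ex\big[\Phi\sqrt\Lambda\big]\le n^{1/4+o(1)}$, and hence $\Ex\,T(D)\le n^{7/4+o(1)}N^2$. By~\eqref{eq:beta}, this proves the lemma.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:red}}\label{app:red}

Write $A=B_n$. Call $A$ \emph{trivial} if it has a zero column or two equal columns. This is a union of $\binom{n+1}2$ events of probability $2^{-n}$, any two of which occur together with probability $O(4^{-n})$. So
\begin{equation}\label{eq:trivial}
\Pr(A\text{ is trivial})=\tbinom{n+1}{2}2^{-n}+O(n^44^{-n}).
\end{equation}
Fix a small constant $\delta_0>0$. Call $A$ \emph{spread} if any $\lfloor\delta_0n\rfloor$ of its columns are linearly independent.

\begin{lemma}\label{lem:sparse}
The probability that $A$ is neither trivial nor spread is at most $(2/5)^n$.
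\end{lemma}

\begin{proof}
There is a minimal dependent set $I$ of columns, of size $k$ with $3\le k\le\delta_0n$. Some $k-1$ rows of $A_{[n]\times I}$ determine the dependency, and all of its coefficients are non-zero. By Erd\H{o}s's theorem~\cite{E}, each remaining row outside $I$ satisfies it with probability at most $3/8$, independently. The probability is thus at most $\sum_k\binom nk^2(3/8)^{n-2k}$.
\end{proof}

\begin{lemma}\label{lem:flip}
The probability that $A$ is spread and singular is $O(4^{-n}+p_1)$, where $p_k$ is the probability that $A$ is spread and has corank $k$.
\end{lemma}

\begin{proof}
We flip diagonal entries, as in~\cite{OAI}. Suppose that some kernel vector $w$ has $w_i\ne0$, and flip the entry $A_{ii}$. Pairing with $w$ shows that the new kernel is $\{v\in\ker A:v_i=0\}$. If $A$ is spread, then so is the new matrix, and there are at least $\delta_0n$ choices for $i$. Each matrix arises in at most $n$ ways, so $p_k\le p_{k-1}/\delta_0$. By Theorem~\ref{thm:LYY}, the corank is $O(1)$ outside an event of probability $4^{-n}$.
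\end{proof}

\begin{lemma}\label{lem:G1}
If $\varepsilon_0>0$ is small enough, then with probability $1-O(2^{-n})$ the following holds. If $A$ is spread and has corank one, then at least $\varepsilon_0n$ indices satisfy~\textup{(G1)}.
\end{lemma}

\begin{proof}
Write $\varepsilon=\varepsilon_0<\delta_0$. The standard bound $\|A-\one\one^T/2\|=O(\sqrt n)$ fails with probability at most $4^{-n}$. If the conclusion fails, then the unit kernel vector has norm at most $\varepsilon$ outside a set $I$ of size $\lfloor\varepsilon n\rfloor$. Fix an $\varepsilon$-net, of size at most $(3/\varepsilon)^{\varepsilon n}$, in the unit sphere of $\R^I$. Then $\|Aw-\alpha\one\|=O(\varepsilon\sqrt n)$ for some $w$ in the net and some $\alpha\in\varepsilon\Z$ with $|\alpha|\le2\sqrt n$. So all but $\varepsilon n$ rows $x$ satisfy $|x\cdot w-\alpha|\le\eta$, where $\eta=O(\sqrt\varepsilon)$.

Each row does so with probability at most $1/2$. This is clear if some $|w_i|>2\eta$, and otherwise follows from the Berry--Esseen theorem. We have thus found an event, determined by the columns in $I$, of probability at most $2^{-n+O(\varepsilon\log(1/\varepsilon)n)}$.

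Condition on these columns, which we may assume are independent. Choose $I'\subset I^c$ such that $A_{I'\times I}$ maps $\ker A_{I\times I}$ isomorphically onto $\R^{I'}$. The principal submatrix on $I\cup I'$ is then invertible, whatever its other entries. Indeed, if $(a,b)$ is in its kernel, then pairing with $\ker A_{I\times I}$ gives $b=0$, and then $a=0$. Reveal the columns in $I'$, and apply Theorem~\ref{thm:LYY} to the Schur complement. The conditional probability that $A$ is singular is at most $e^{-cn}$, where $c$ does not depend on $\varepsilon$. Now sum over $I$.
\end{proof}

\begin{lemma}\label{lem:G2}
With probability $1-O(4^{-n})$ the following holds. If $A$ is spread and has corank one, then all but $o(n)$ of the indices with $v_i\ne0$ satisfy~\textup{(G2)}.
\end{lemma}

\begin{proof}
We assume the conclusion of Observation~\ref{obs:corank}. Call a prime power \emph{popular} if it divides at least $n^{0.98}$ non-zero entries of $v$. Each of the next two claims holds outside an event of probability $4^{-n}$.

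\medskip\noindent\textbf{Claim 1:} No prime power $q>\exp(n^{0.1})$ is popular.

\begin{proof}[Proof of Claim 1]
Let $J$ be a set of $\lceil n^{0.98}\rceil$ indices with $0\ne v_i\equiv0\pmod q$. The columns outside $J$ are independent, since $v_J\ne0$. The vector $\theta=v_{J^c}/q$ has order $q$ modulo $1$, and every row of $A_{[n]\times J^c}$ annihilates it. So $\rho(\theta)\le\exp(-n^{0.09})$, by Lemma~\ref{lem:digit}.

There is a set $J_0\subset J$ of size at most $n^{0.6}$ such that the rows of $A_{[n]\times J^c}$ in $J^c\cup J_0$ have full rank. These rows leave at most $n^{n/2}$ candidates for $\theta$, and the rows in $J\setminus J_0$ are independent of them. Summing over $J$ and $J_0$, the probability is at most $4^nn^{n/2}\exp(-n^{1.07}/2)$.
\end{proof}

\noindent\textbf{Claim 2:} Fewer than $n^{0.05}$ primes in $[n^{0.1},\exp(n^{0.1})]$ are popular.

\begin{proof}[Proof of Claim 2]
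Let $q$ be a product of $\lceil n^{0.05}\rceil$ distinct such primes, so that $q=e^{o(n)}$, and let $\theta=v\bmod q$. Apply Theorem~\ref{thm:containers} with $s=\lfloor\sqrt n\rfloor$, and use~\eqref{eq:expose}. Thin containers contribute at most $n^{-n/5}$, so suppose that the container of $\theta$ is full. Put $X=q^{1/(16\log n)}\ge\exp(n^{0.04})$.

If $|C|\le X$, then $|C|\,\theta$ is supported on $I$ and has order at least $\sqrt q$. Since $A$ is spread, Lemma~\ref{lem:digit} gives $\rho(\vartheta)\le\rho(|C|\vartheta)\le X^{-2}$. Such containers contribute at most $n^sX^{s-n}$.

Suppose that $|C|>X$. For $a\in C$, let $z(a)=\gcd(a,|C|)$. The prime factors of $|C|$ are popular, so $\prod_{j\notin I}z(\theta_j)\ge\exp(n^{1.02}/2)$. On the other hand, the mean of $\sqrt{z(a)}$ over $C$ is at most $\prod_{\ell\mid q}(1+\ell^{-1/2})\le3$. By Markov's inequality, such vectors $\theta$ contribute at most $n^s4^n\exp(-n^{1.02}/4)$. Now sum over $q$.
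\end{proof}

By the claims, the least common multiple $q_0$ of the popular prime powers is at most $\exp(n^{0.3})$. If $v_i\ne0$, set $v_i'=\gcd(v_i,q_0)$ and $v_i''=|v_i|/v_i'$. Each prime divides fewer than $n^{0.98}$ of the $v_i''$. So all but $n^{0.98}$ of them are odd, and
$$\sum_i\log\gamma[v_i'']\le n^{0.98}\log|\gamma|\le n^{1.98}\log n.$$
Hence $\gamma[v_i'']>\exp(n^{0.99})$ for only $o(n)$ indices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:red}]
By~\eqref{eq:trivial} and Lemmas~\ref{lem:sparse} and~\ref{lem:flip}, it suffices to show that $p_1=O(2^{-n}+\beta_n)$. By Lemmas~\ref{lem:G1} and~\ref{lem:G2}, outside an event of probability $O(2^{-n})$, a spread matrix of corank one has at least $\varepsilon_0n/2$ good indices. After a uniformly random permutation of the indices, its last three indices are then good with probability $\Omega(1)$. Such a permutation preserves the distribution of $A$, and the lemma follows.
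\end{proof}

\end{document}
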